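\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{\mathsf{vol}}
\DeclareMathOperator{\res}{\mathsf{res}}
\DeclareMathOperator{\loc}{\mathsf{loc}}
\DeclareMathOperator{\sgn}{\mathsf{sgn}}
\DeclareMathOperator{\Newt}{\mathsf{Newt}}
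\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\uc}{\underline{c}}
\newcommand{\ua}{\underline{a}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Spr}{\mathcal{B}}
\newcommand{\Spa}{\mathcal{S}}

\title{Webs for cluster monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cluster monomial in the homogeneous coordinate ring of the Grassmannian $\Gr(r,n)$ is, up to sign, the invariant of a single planar $\SL_r$-\emph{web}. This holds for all $r$ and $n$. For Grassmannians, it settles the planarity conjecture of Fomin--Pylyavskyy and its extension to higher rank. In particular, in every rank there is a web basis containing all cluster monomials.

The proof works with the transposed shape. Rectangular \emph{fluctuating tableaux} index the components of a Spaltenstein variety, and the volumes of these components give a basis of invariants that multiplies positively. We show that cluster monomials belong to the dual basis, and that a component with an open orbit contributes a vertex of its own to a Newton polytope. This vertex is the web.
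\end{abstract}

\maketitle

\section{Introduction}

A web is a planar graph that stands for an invariant polynomial. The ring $R$ of $\SL_r$-invariants of $n$ vectors, which is the homogeneous coordinate ring of $\Gr(r,n)$, is spanned by the invariants of webs. It is also a cluster algebra \cite{Scott}, and so has a second distinguished family of elements, the \emph{cluster monomials}. These are defined by repeated division and usually have no evident closed form. Fomin and Pylyavskyy \cite{FP} conjectured for $r=3$ that every cluster monomial is the invariant of one of Kuperberg's non-elliptic webs \cite{Kuperberg}. The conjecture that cluster monomials are given by planar diagrams for every $r$ appears in work of Fraser and Pylyavskyy \cite{FraserPylyavskyy}, in the wider setting of marked surfaces.

Our starting point is the work of Gaetz, Pechenik, Pfannerer, Striker, and Swanson. They introduced fluctuating tableaux and promotion permutations \cite{GPPSS-prom} in order to find good web bases beyond $r=3$, and obtained such bases for $r=4$ and in Pl\"ucker degree two \cite{GPPSS-4,GPPSS-2}. Cluster algebras are among the intended applications of that program. Web bases with prescribed leading terms exist in every rank \cite{Fontaine,Bo}, but they depend on many choices. For cluster theory one first needs to know whether \emph{any} choice of webs can capture the cluster monomials.

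Our main result, Theorem~\ref{thm:main}, is that one can:
\begin{center}
\emph{For all $r$ and $n$, every cluster monomial in $R$ is, up to sign, the invariant of a web.}
\end{center}
To our knowledge, the published cases with $r\geq3$ are confined to small Grassmannians or low degree. They include $\Gr(3,n)$ for $n\le 8$ \cite{FP}, the Grassmannians $\Gr(3,9)$ and $\Gr(4,8)$ \cite{Fraser-braid}, and Pl\"ucker degree two \cite{Fraser-two}. Cluster monomials are known to lie in the dual semicanonical and dual canonical bases \cite{GLS-flag,KKKO}. This does not imply the theorem, since already for $r=3$ the web basis is not dual canonical \cite{KK}.

\begin{example}\label{ex:intro}
Let $r=3$ and $n=5$. The product $P_{124}P_{134}$ of two Pl\"ucker coordinates is a cluster monomial. The tripods representing its two factors cross. However,
\[
P_{124}P_{134}=\det(v_1\times v_2,\ v_3\times v_4,\ v_4\times v_1),
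\]
and the right side is the invariant of a planar web with four internal vertices.
\end{example}

We do not follow webs through mutations. Instead, we study an element of Pl\"ucker degree $d$ through invariants of $\SL_d$, using the duality of Fraser--Lam--Le \cite{FLL}. The proof has four steps.
\begin{enumerate}[(1)]
\item The components $Z$ of a Spaltenstein variety give a basis $\{b_Z\}$ of $\SL_d$-invariants and a dual basis $\{\psi_Z\}$ of $R$. A web is a multiple of $\psi_Z$ when the corresponding monomial in certain network coordinates occurs in $b_Z$ and in no other $b_{Z'}$ (see \eqref{eq:expansion}).
\item Every cluster monomial is a multiple of $\psi_Z$ for a component $Z$ with an open orbit (see Proposition~\ref{prop:cluster}).
\item If $b_Z$ had no monomial of its own, then its powers would be dominated by products of the other $b_{Z'}$, up to a factor independent of the exponent (see the proof of Theorem~\ref{thm:rigid}).
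\item For a component with an open orbit, this contradicts the semicontinuity of spaces of homomorphisms (see Proposition~\ref{prop:key}).
\end{enumerate}

Several ingredients are classical. The basis $\{b_Z\}$ is the Springer basis, in the polynomial form of Joseph and Hotta \cite{Hotta}. Its relation to webs was studied by Fontaine--Kamnitzer--Kuperberg \cite{FKK}. Multiplying such cycles by degeneration goes back to Anderson--Kogan \cite{AK} and Baumann--Kamnitzer--Knutson \cite{BKK}. We give short proofs of the forms of these results that we need. Step (2) uses the categorification of Jensen--King--Su \cite{JKS} and is modeled on arguments of Geiss--Leclerc--Schr\"oer \cite{GLS-rigid}. Passing to high powers to remove a fixed factor is a familiar device for ordered semirings \cite{Strassen}. The main new step is (4), together with its use to produce webs.

Section~\ref{sec:webs} introduces webs and the network coordinates. Section~\ref{sec:springer} constructs the two bases and proves their positivity properties. Section~\ref{sec:chains} locates the cluster monomials in the dual basis, and Section~\ref{sec:main} proves the main theorem. Section~\ref{sec:bases} returns to web bases and promotion.

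\section{Webs and ladders}\label{sec:webs}

In this section we recall webs and express their invariants as coefficients of one determinant.

\subsection{Webs}

Fix $2\le r\le n-2$. Let $R$ be the ring of $\SL_r$-invariant polynomials in vectors $v_1,\dots,v_n\in\C^r$, with the cluster structure of \cite{Scott}. A \emph{cluster monomial} is a monomial in the mutable and frozen variables of one seed.

A \emph{type} of degree $d\geq1$ is a sequence $\uc=(c_1,\dots,c_n)$ of integers $0\le c_i\le d$ with sum $N\coloneqq rd$. It cuts $[N]=\{1,\dots,N\}$ into consecutive \emph{blocks} of sizes $c_1,\dots,c_n$. Let $\beta(j)$ be the index of the block containing $j$, and call $j$ \emph{internal} if $\beta(j)=\beta(j+1)$. We use the same words for any sequence of nonnegative integers. The part $R_{\uc}$ of $R$ of multidegree $\uc$ has a basis indexed by the semistandard tableaux with $r$ rows, $d$ columns, and content $\uc$.

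\begin{definition}
A \emph{web} is a bipartite graph embedded in a disk, with positive integer edge multiplicities, in which every internal vertex has degree $r$, counted with multiplicity. Its boundary vertices are black, have degree one, and are numbered $1,\dots,N$ clockwise.

A \emph{proper labeling} assigns an $m$-element subset of $[r]$ to each edge of multiplicity $m$, so that the sets at each internal vertex partition $[r]$. The labels of the boundary edges form a word $w=w_1\cdots w_N$. The \emph{invariant} of type $\uc$ of a web $W$ is
\[
[W]\coloneqq\sum\sgn(w)\prod_{j=1}^N (v_{\beta(j)})_{w_j}\ \in R_{\uc},
\]
where the sum runs over proper labelings and $\sgn(w)$ is $-1$ raised to the number of inversions of $w$.
\end{definition}

Up to a global sign, $[W]$ is the usual tensor contraction \cite{FLL}. Merging the boundary vertices of each block gives a planar tensor diagram on $n$ boundary vertices, as in \cite{FP}.

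\subsection{Transposed invariants}

Let $A$ be the ring of $\SL_d$-invariant polynomials in vectors $m_1,\dots,m_N\in\C^d$, and write $\Delta_J$ for its Pl\"ucker coordinates. Let $\M_k$ be the space of multilinear $\SL_d$-invariants of $kd$ vectors, so that $\M_r\subset A$. Let $\M_{\uc}\subset\M_r$ consist of the invariants that are alternating within each block. Its dimension is the number of $d$-row rectangular fluctuating tableaux of type $\uc$ \cite[\S2]{GPPSS-prom}. These are the transposes of the semistandard tableaux above, so $\dim\M_{\uc}=\dim R_{\uc}$.

The two spaces are linked by the $N\times N$ determinant
\begin{equation}\label{eq:Omega}
\Omega_{\uc}(m,v)\coloneqq\det\bigl(v_{\beta(j)}\otimes m_j\bigr)_{j=1}^N
=\sum_w\sgn(w)\,\Delta_{w^{-1}(1)}\cdots\Delta_{w^{-1}(r)}\prod_{j=1}^N(v_{\beta(j)})_{w_j}.
\end{equation}
This is a Laplace expansion, summed over words that use each letter of $[r]$ exactly $d$ times. Note that $\Omega_{\uc}\in\M_{\uc}\otimes R_{\uc}$.

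\begin{lemma}\label{lem:nondeg}
The tensor $\Omega_{\uc}$ is nondegenerate. Every element of $\M_{\uc}$ with integer coefficients is an integer combination of the coefficients of $\Omega_{\uc}$, viewed as a polynomial in $v$.
\end{lemma}

\begin{proof}
The terms of the determinant correspond to bijective fillings of the $r\times d$ rectangle by $[N]$. The monomial in $m$ records the column of each entry. The monomial in $v$ records how many entries of each block lie in each row. For a semistandard tableau $T$, let $m^T$ and $v^T$ be the monomials of its standardization.

The coefficient of $v^Tm^{T'}$ is a signed count of the fillings by $[n]$ that have the row contents of $T$ and the column contents of $T'$. Among the fillings with the row contents of $T$, the tableau $T$ is the unique one whose sequence of column sums is lexicographically least. Hence these coefficients form a triangular matrix with diagonal entries $\pm1$. Its size is $\dim\M_{\uc}$, and both claims follow.
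\end{proof}

\subsection{Ladders}

Start from the $d\times N$ matrix whose columns are $e_1,\dots,e_d,0,\dots,0$. Apply a sequence of column operations $m_j\mapsto m_j+y\,m_i$ with $|i-j|=1$, each with its own variable $y$, and call the result $m(y)$. We draw the sequence as a \emph{ladder} \cite{CKM}. It has $N$ uprights, directed from bottom to top, and a rung directed from upright $i$ to upright $j$ for each operation. By the Lindstr\"om--Gessel--Viennot lemma, $\Delta_J(m(y))$ is the generating function of families of disjoint paths from the bottoms of the first $d$ uprights to the tops of the uprights in $J$.

Let $\alpha$ assign a nonnegative integer to each rung. Send a flow of $r$ into each of the first $d$ uprights, a flow of $0$ into the others, and the flow $\alpha$ along the rungs. Call $\alpha$ \emph{admissible} if every edge carries a flow in $[0,r]$ and every upright ends with flow $1$.

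An admissible $\alpha$ determines a web $W_\alpha$. Color white the tails of the rungs and the bottoms of the first $d$ uprights. Color all other vertices black, and insert bivalent vertices to make the graph bipartite. An edge with flow $f$ receives multiplicity $f$ if it is directed from white to black, and $r-f$ otherwise. Edges of multiplicity $0$ are deleted. After complementing the labels of the edges of the second kind, a proper labeling of $W_\alpha$ is an $r$-tuple of path families with total flow $\alpha$. So \eqref{eq:Omega} gives the following form of the duality in \cite{FLL}:
\begin{equation}\label{eq:ladder}
\Omega_{\uc}(m(y),v)=\sum_{\alpha\text{ admissible}}y^\alpha\,[W_\alpha].
\end{equation}

The \emph{standard ladder} is built in rounds $j=d,d-1,\dots,1$. Round $j$ has, for $l=1,\dots,N-d$ in this order, a rung with variable $y_{jl}$ from upright $j+l-1$ to upright $j+l$. The following fact is well known.

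\begin{lemma}\label{lem:chart}
For the standard ladder, each $y_{jl}$ is a Laurent monomial of degree zero in the $\Delta_J(m(y))$, and the row spaces of the matrices $m(y)$ are dense in $\Gr(d,N)$.
\end{lemma}

\begin{proof}
For $0\le j\le d$ and $0\le l\le N-d$, let $\Delta(j,l)$ be the minor on the columns
\[
\{l+1,\dots,l+j\}\cup\{N-d+j+1,\dots,N\}.
\]
Consider a path family for this minor. Path $i$ cannot move before round $i$. If $i>j$, it cannot reach its endpoint in a later round. If $1<i\le j$, it must be out of the way before path $i-1$ moves. By induction on $i$, each path $i$ therefore makes all its steps in round $i$. Thus
\[
\Delta(j,l)=\prod_{i\le j}\prod_{l'\le l}y_{il'}\cdot\prod_{i>j}\prod_{l'}y_{il'},
\qquad
y_{jl}=\frac{\Delta(j,l)\,\Delta(j-1,l-1)}{\Delta(j-1,l)\,\Delta(j,l-1)}.
\]
Density follows because there are $d(N-d)$ variables.
\end{proof}

\section{Springer bases and positivity}\label{sec:springer}

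We now construct a basis of $A$ whose products and ladder expansions are both nonnegative. It will matter later that the terms of a product can be read from a geometric limit.

\subsection{Volumes and fusion}

Let $E_k\coloneqq(\C[t]/t^k)^d$. The \emph{Springer fiber} $\Spr_k$ is the variety of complete flags $F_0\subset\dots\subset F_{kd}$ of submodules of $E_k$. It has pure dimension $k\binom d2$, and its components are indexed by the standard tableaux of a $d\times k$ rectangle \cite{Spaltenstein}. So it has $\dim\M_k$ components. Each is stable under the connected group $\Aut(E_k)$ of module automorphisms.

Let $h_j$ be the first Chern class of $F_j/F_{j-1}$. The \emph{volume} of a cycle $C$ in a complete flag variety is the polynomial
\[
\vol_C(\xi)\coloneqq\int_C\exp\Bigl(\sum_j\xi_jh_j\Bigr).
\]
Put $\gamma(\xi)\coloneqq(1,\xi,\xi^2/2!,\dots,\xi^{d-1}/(d-1)!)$. By the Weyl dimension formula, the volume of $\Spr_1=\Fl(\C^d)$ is
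\begin{equation}\label{eq:vandermonde}
\prod_{i<j}\frac{\xi_j-\xi_i}{j-i}=\det\bigl(\gamma(\xi_1),\dots,\gamma(\xi_d)\bigr).
\end{equation}

Let $Z_1,\dots,Z_s$ be components of $\Spr_{k_1},\dots,\Spr_{k_s}$, and let $k=\sum k_j$. For $z\in\C$, set
\[
E(z)\coloneqq\Bigl(\C[t]\Big/\prod_{j=1}^s(t-jz)^{k_j}\Bigr)^d.
\]
We identify all these vector spaces by using polynomials of degree less than $k$. Then $E(0)=E_k$. For $z\neq0$, the module $E(z)$ is the direct sum of the $E_{k_j}$, with $t$ shifted by $jz$ on the $j$th summand.

Fix a set partition $[kd]=J_1\sqcup\dots\sqcup J_s$ with $|J_j|=k_jd$. For $z\neq0$, flags $F^j\in Z_j$ give a flag
\begin{equation}\label{eq:shuffle}
G_p\coloneqq\bigoplus_j F^j_{|J_j\cap[p]|}
\end{equation}
in $E(z)$. This embeds $Z_1\times\dots\times Z_s\times\C^\times$ in $\Fl(E_k)\times\C$. The fiber of its closure over $z=0$ is an effective cycle of dimension $k\binom d2$ supported in $\Spr_k$. It is therefore a positive combination of components of $\Spr_k$. We call it the \emph{fusion} of $Z_1,\dots,Z_s$.

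\begin{proposition}\label{prop:springer}
There is a unique basis $\{b_Z\}$ of $\M_k$, indexed by the components of $\Spr_k$, such that $b_Z(\gamma(\xi_1),\dots,\gamma(\x_{kd}))=\vol_Z(\xi)$. Extend $Z\mapsto b_Z$ linearly. If $C$ is the fusion of $Z_1,\dots,Z_s$, then
\[
b_C=b_{Z_1}(m_{J_1})\cdots b_{Z_s}(m_{J_s}),
\]
where $m_J$ lists the vectors indexed by $J$ in increasing order.
\end{proposition}

\begin{proof}
The fusion is rationally equivalent to the general fiber. So its volume is the product of the volumes of the $Z_j$, each in the variables indexed by $J_j$.

The substitution $m_j=\gamma(\xi_j)$ is injective on multilinear functions. By \eqref{eq:vandermonde}, it sends a product of $k$ determinants to the volume of a fusion of $k$ copies of $\Spr_1$. Such products span $\M_k$. Hence the image of $\M_k$ lies in the span of the $\vol_Z$. There are only $\dim\M_k$ of these, so they form a basis of the image.
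\end{proof}

\subsection{Simple transpositions}

Let $\pi_j$ be the $\mathbb P^1$-bundle that forgets $F_j$. Call a component $Z$ \emph{$j$-vertical} if $tF_{j+1}\subset F_{j-1}$ for all $F\in Z$. Equivalently, $Z$ is a union of fibers of $\pi_j$. Let $s_j$ exchange $m_j$ and $m_{j+1}$. The next lemma is a form of Hotta's formula \cite{Hotta}.

\begin{lemma}\label{lem:hotta}
If $Z$ is $j$-vertical, then $s_jb_Z=-b_Z$. Otherwise, $s_jb_Z-b_Z$ is a nonnegative combination of the $b_{Z'}$ with $Z'$ $j$-vertical.
\end{lemma}

\begin{proof}
Write $\eta=\exp(\sum\xi_ih_i)$, and let $s_j$ exchange $\xi_j$ and $\xi_{j+1}$. Then
\[
\pi_j^*\pi_{j*}\eta=\frac{\eta-s_j\eta}{h_{j+1}-h_j}.
\]
This is antisymmetric in $\xi_j$ and $\xi_{j+1}$, which proves the first claim.

If $Z$ is not $j$-vertical, then $t\colon F_{j+1}/F_j\to F_j/F_{j-1}$ is a nonzero section on $Z$ of a line bundle of class $h_j-h_{j+1}$. Let $D$ be its divisor. The cycle $\pi_j^*\pi_{j*}D$ is effective and consists of $j$-vertical components. Its volume is
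\[
\int_Z(h_j-h_{j+1})\,\pi_j^*\pi_{j*}\eta=s_j\vol_Z-\vol_Z.\qedhere
\]
\end{proof}

\subsection{The positive cone}

Let $\ua=(a_1,\dots,a_N)$ be a sequence of nonnegative integers with sum $kd$. Substituting $m_i$ for every vector in the $i$th block of $\ua$ defines a surjection $\res_{\ua}$ from $\M_k$ onto the part of $A$ of multidegree $\ua$. Its kernel is the sum of the spaces $(s_j-1)\M_k$ over internal $j$.

By Lemma~\ref{lem:hotta}, this kernel is spanned by the $b_Z$ such that $Z$ is $j$-vertical for some internal $j$. Call the other components \emph{$\ua$-free}. The elements $\res_{\ua}b_Z$, for all $\ua$ and all $\ua$-free $Z$, form a basis of $A$. Let $A^+$ be the cone of their nonnegative real combinations.

\begin{proposition}\label{prop:cone}
The cone $A^+$ contains the Pl\"ucker coordinates and is closed under multiplication. For every ladder and every $f\in A^+$, the polynomial $f(m(y))$ has nonnegative coefficients.
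\end{proposition}

\begin{proof}
The first sentence follows from \eqref{eq:vandermonde} and Proposition~\ref{prop:springer}.

By Lemma~\ref{lem:hotta}, each operator $(1+s_j)/2$ has nonnegative entries in the basis $\{b_Z\}$. Take the product of these operators over the $j$ internal to $\ua$. Its powers converge to the operator $\sigma$ that averages over all permutations within blocks, so $\sigma$ has nonnegative entries too.

For $|i-j|=1$, consider the derivation $D=m_i\cdot\partial/\partial m_j$. We have $D\res_{\ua}b=a_j\res_{\ua'}\sigma b$, where $\ua'$ is obtained from $\ua$ by moving one unit from $a_j$ to $a_i$. (If $a_j=0$, the left side is zero.) Hence $D$ preserves $A^+$.

A column operation acts by $\exp(yD)$. So every coefficient of $f(m(y))$ is the value of an element of $A^+$ at the initial matrix. Only the multidegrees $(k,\dots,k,0,\dots,0)$ contribute to this value. In such a multidegree, $A^+$ is the ray spanned by $\Delta_{[d]}^k$, whose value is $1$.
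\end{proof}

Let $\Fl_{\ua}$ be the variety of partial flags $G_0\subset\dots\subset G_N$ in $E_k$ with $\dim G_p/G_{p-1}=a_p$. For $f\in A^+$ of multidegree $\ua$, let $|f|\subset\Fl_{\ua}$ be the union of the images of the $\ua$-free components that occur in $f$. Then $|f+g|=|f|\cup|g|$ for $f,g\in A^+$ of the same multidegree.

\begin{lemma}\label{lem:support}
Let $f=b_{Z_1}(m_{J_1})\cdots b_{Z_s}(m_{J_s})$, where the subsets $J_j\subset[N]$ may now overlap. Then $|f|$ is the set of limits, along sequences $z\to0$ with $z\neq0$, of the partial flags $(G_p)_{0\le p\le N}$ in $E(z)$ given by \eqref{eq:shuffle} with $F^j\in Z_j$.
\end{lemma}

\begin{proof}
Let $\ua$ be the multidegree of $f$. Order the repeated copies of each vector. This writes $f=\res_{\ua}b_C$ for a fusion $C$. By properness, the set $L$ of limits is the image of the support of $C$ in $\Fl_{\ua}$. In particular $|f|\subset L$.

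For $z\neq0$, the partial flag $G$ determines every $F^j$, by intersection with the summands of $E(z)$. So $L$ is a fiber of an irreducible variety of dimension $k\binom d2+1$ that dominates the line. Hence $L$ has pure dimension $k\binom d2$. A component of $C$ that is not $\ua$-free has an image of smaller dimension. Thus $L$ is covered by the images of the $\ua$-free components of $C$.
\end{proof}

\subsection{The dual basis}

The \emph{Spaltenstein variety} $\Spa_{\uc}$ consists of the flags
\[
0=F_0\subset F_1\subset\dots\subset F_n=E_r,\qquad \dim F_i/F_{i-1}=c_i,\qquad tF_i\subset F_{i-1}.
\]
It has pure dimension $r\binom d2-\sum_i\binom{c_i}2$. Its components are indexed by the $d$-row rectangular fluctuating tableaux of type $\uc$, which record the Jordan types of the $F_i$ at a general point \cite{Spaltenstein}.

The complete flags refining the points of a component $Z$ form a component of $\Spr_r$, which we also denote by $Z$. It is $j$-vertical for every $j$ internal to $\uc$. By Lemma~\ref{lem:hotta} and a count, these $b_Z$ form a basis of $\M_{\uc}$.

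\begin{definition}
The \emph{dual Springer basis} $\{\psi_Z\}$ of $R_{\uc}$ is defined by $\Omega_{\uc}=\sum_Zb_Z(m)\,\psi_Z(v)$, where $Z$ runs over the components of $\Spa_{\uc}$.
\end{definition}

This is a basis by Lemma~\ref{lem:nondeg}. Write $\langle f,\alpha\rangle$ for the coefficient of $y^\alpha$ in $f(m(y))$. For every ladder, \eqref{eq:ladder} and Proposition~\ref{prop:cone} give
\begin{equation}\label{eq:expansion}
[W_\alpha]=\sum_Z\langle b_Z,\alpha\rangle\,\psi_Z,\qquad\langle b_Z,\alpha\rangle\geq0.
\end{equation}

\section{Rigid chains and cluster monomials}\label{sec:chains}

The goal of this section is to show that every cluster monomial is a multiple of some $\psi_Z$, and that the component $Z$ has an open orbit.

\subsection{Chains}

A \emph{chain} is a finite-dimensional $\C[t]$-module together with a filtration $0=F_0\subset\dots\subset F_n$ by submodules, where $F_n$ is the whole module. Morphisms are module maps that preserve the filtrations, and we write $\hom$ for $\dim\Hom$. The points of $\Spa_{\uc}$ are chains, and their isomorphism classes are the orbits of $\Aut(E_r)$.

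Let $F\in\Spa_{\uc}$ and $F'\in\Spa_{\uc'}$, where the types have degrees $d$ and $d'$. Let $H$ be the space of all linear maps $F_n\to F'_n$. Let $\mathfrak p\subset H$ consist of the maps with $g(F_i)\subset F'_i$ for all $i$, and let $\mathfrak n\subset H$ consist of those with $g(F_i)\subset F'_{i-1}$ for all $i$. Put $\partial g=tg-gt$ and
\[
\Ext^1(F,F')\coloneqq\partial^{-1}(\mathfrak n)/(\mathfrak p+\ker\partial).
\]
A map $g\in\partial^{-1}(\mathfrak n)$ defines an extension of $F$ by $F'$, namely the point of $\Spa_{\uc+\uc'}$ with subspaces $\{(f'+gf,f):f'\in F_i',\ f\in F_i\}$. Scaling $g$ to zero degenerates this extension to $F'\oplus F$.

For $F'=F$, the Zariski tangent space to the equations of $\Spa_{\uc}$ is $\partial^{-1}(\mathfrak n)/\mathfrak p$. So $\Ext^1(F,F)$ is the quotient of this tangent space by the tangent space to the orbit. The following is a version of Crawley-Boevey's formula \cite{CB}.

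\begin{lemma}\label{lem:ext}
We have
\[
\dim\Ext^1(F,F')=\hom(F,F')+\hom(F',F)-rdd'-\sum_ic_ic'_i.
\]
The orbit of $F$ has codimension $\frac12\dim\Ext^1(F,F)$ in $\Spa_{\uc}$.
\end{lemma}

\begin{proof}
Under the trace pairing, the annihilator of $\im\partial+\mathfrak n$ is $\Hom(F',F)$. Hence
\[
\dim\partial^{-1}(\mathfrak n)=\dim\ker\partial+\dim(\im\partial\cap\mathfrak n)=\dim\mathfrak n+\hom(F',F).
\]
Also $\dim(\mathfrak p+\ker\partial)=\dim\mathfrak p+rdd'-\hom(F,F')$ and $\dim\mathfrak p-\dim\mathfrak n=\sum c_ic_i'$. This proves the formula. The orbit has dimension $rd^2-\hom(F,F)$, while $\dim\Spa_{\uc}=\frac12(rd^2-\sum c_i^2)$. The second claim follows.
\end{proof}

\begin{definition}
A point $F\in\Spa_{\uc}$ is \emph{rigid} if $\Ext^1(F,F)=0$. Its orbit is then open, so $F$ lies on exactly one component $Z$. We also call $Z$ \emph{rigid}, and we write $\psi_F$ for $\psi_Z$.
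\end{definition}

By Lemma~\ref{lem:ext}, if $F$ is rigid, then
\begin{equation}\label{eq:minimal}
\hom(F,F')+\hom(F',F)\geq2\hom(F,F)\qquad\text{for all }F'\in\Spa_{\uc}.
\end{equation}

Let $L_i\subset\C[[t]]^d$ be the preimage of $F_i$, and identify $L_n$ with $L_0$ through multiplication by $t^r$. With the inclusions $L_{i-1}\to L_i$ and the maps $t\colon L_i\to L_{i-1}$, these lattices form a Cohen--Macaulay module over the algebra that Jensen--King--Su \cite{JKS} attach to $\Gr(n-r,n)\cong\Gr(r,n)$. Every Cohen--Macaulay module arises in this way. An extension of two such modules splits over $\C[[t]]$ at the vertex $n$, so their groups $\Ext^1$ are the ones defined above. In our notation, the categorification of $R$ reads as follows.

\begin{theorem}[\cite{JKS}, building on \cite{GLS-rigid,GLS-flag}]\label{thm:JKS}
To each cluster monomial $x\neq1$ of multidegree $\uc$ one can attach a rigid $F_x\in\Spa_{\uc}$, unique up to isomorphism, with the following properties.
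\begin{enumerate}[(i)]
\item If $x$ and $x'$ are monomials in the same seed, then $F_{xx'}\cong F_x\oplus F_{x'}$.
\item If $xx'=x^++x^-$ is an exchange relation, then $\Ext^1(F_x,F_{x'})$ and $\Ext^1(F_{x'},F_x)$ are one-dimensional. The two nonsplit extensions are $F_{x^+}$ and $F_{x^-}$, in some order.
\end{enumerate}
\end{theorem}

\subsection{Direct sums}

Let $d=d'+d''$ and write $E_r=E'\oplus E''$ accordingly. Let $\T=\C^\times$ act on $E_r$ by scaling $E''$.

\begin{lemma}\label{lem:product}
Let $Z'$ and $Z''$ be components of $\Spa_{\uc'}$ and $\Spa_{\uc''}$. If $\psi_Z$ occurs in $\psi_{Z'}\psi_{Z''}$, then $Z$ contains $F'\oplus F''$ for all $F'\in Z'$ and $F''\in Z''$.
\end{lemma}

\begin{proof}
Put $\uc=\uc'+\uc''$. In the $i$th block of $\uc$, take the first $c_i'$ vectors from $\C^{d'}$ and the remaining ones from $\C^{d''}$. Denote the resulting list by $m'\oplus m''$. Then
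\[
\Omega_{\uc}(m'\oplus m'',v)=\pm\,\Omega_{\uc'}(m',v)\,\Omega_{\uc''}(m'',v).
\]
So the coefficient of $\psi_Z$ in $\psi_{Z'}\psi_{Z''}$ is, up to sign, the coefficient of $b_{Z'}(m')b_{Z''}(m'')$ in $b_Z(m'\oplus m'')$. We compute the latter by localization.

The pattern in which $m'$ and $m''$ are interleaved picks out a component $X\cong\Fl(E')\times\Fl(E'')$ of $\Fl(E_r)^\T$. It meets $\Spr_r$ in the product of the two smaller Springer fibers, which has pure dimension $p=r\binom d2-rd'd''$. Let $C$ be a $\T$-stable cycle of dimension $r\binom d2$ in $\Fl(E_r)$. By the localization theorem for equivariant Chow groups \cite{EG}, its class is uniquely a Laurent polynomial in the equivariant parameter $u$, with coefficients in the rational Chow group of the fixed locus. Let $\loc(C)$ be the part on $X$ of the coefficient of $u^{-rd'd''}$. It is a class of dimension $p$.

Apply the localization theorem to $Z$ itself. This shows that $\loc(Z)$ is represented by a $p$-cycle on $Z\cap X$, that is, by a combination of products $Z'\times Z''$ contained in $Z$. It remains to show, for every combination $C$ of components of $\Spr_r$, that $b_C(m'\oplus m'')$ is the invariant corresponding to the volume of $\loc(C)$.

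Both sides are linear in $C$. So we may assume that $C$ is a fusion of $r$ copies of $\Spr_1$ along a partition $J_1,\dots,J_r$, and then $b_C=\prod\Delta_{J_j}$. The fusion family is $\T$-stable, so we may compute $\loc(C)$ on its general fiber $\Fl(\C^d)^r$. If some $J_j$ does not index exactly $d'$ of the vectors $m'$, then both sides vanish. Otherwise the fiber meets $X$ in $(\Fl(\C^{d'})\times\Fl(\C^{d''}))^r$.

The normal bundle of this intersection has one weight $\pm u$ for each pair in a set $J_j$ that indexes one vector from $m'$ and one from $m''$. With a suitable sign for $u$, the weight is $-u$ exactly when the vector from $m''$ comes first. So $\loc(C)$ is the class of the intersection, times the product of the signs of the $r$ shuffles. By \eqref{eq:vandermonde}, its volume corresponds to $\prod\Delta_{J_j}(m'\oplus m'')$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $F'$ and $F''$ be rigid, with $\dim\Ext^1(F',F'')=1$. Then at most two components of the Spaltenstein variety $\Spa$ pass through $F=F'\oplus F''$.
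\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ext}, the space $\Ext^1(F,F)$ is two-dimensional, with $\T$-weights $1$ and $-1$, and the orbit of $F$ has codimension one. Choose an affine chart of the partial flag variety centered at $F$ on which $\T$ acts linearly. In it, let $\Sigma$ be a $\T$-stable linear complement to the tangent space of the orbit.

The action map $\Aut(E_r)\times(\Sigma\cap\Spa)\to\Spa$ is smooth at $(1,F)$. Hence $\Sigma\cap\Spa$ is a curve near $F$, with tangent space contained in $\Ext^1(F,F)$. Each component of $\Spa$ through $F$ is swept out by a component of this curve through $F$.

Choose linear functions $p$ and $q$ on $\Sigma$, of weights $1$ and $-1$, that restrict to coordinates on $\Ext^1(F,F)$. The invariant function $pq$ vanishes on every component of the curve through $F$, because the image of such a component under $(p,q)$ is an irreducible $\T$-stable curve through the origin, and hence lies in an axis. So the completed local ring of the reduced curve at $F$ is a quotient of $\C[[p,q]]/(pq)$. It has at most two branches.
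\end{proof}

\subsection{Cluster monomials}

\begin{proposition}\label{prop:cluster}
Every cluster monomial $x\neq1$ is a nonzero multiple of $\psi_{F_x}$.
\end{proposition}

\begin{proof}
If $F'\oplus F''$ is rigid, then it lies on only one component. By Lemma~\ref{lem:product}, the product $\psi_{F'}\psi_{F''}$ is then a multiple of $\psi_{F'\oplus F''}$, and it is nonzero because $R$ is a domain. By Theorem~\ref{thm:JKS}(i), the claim therefore holds for all monomials in a seed once it holds for the variables of that seed. It holds for Pl\"ucker coordinates, since $R_{\uc}$ is one-dimensional when $d=1$. This handles an initial seed.

Suppose that the claim holds for a seed containing $x$, and let $xx'=x^++x^-$ be the exchange relation. The components of $F_{x^+}$ and $F_{x^-}$ are distinct, since their basis elements are proportional to $x^+$ and $x^-$. Both contain $F_x\oplus F_{x'}$, by Theorem~\ref{thm:JKS}(ii). By Lemma~\ref{lem:two}, no other component does. So Lemma~\ref{lem:product} gives
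\[
x\,\psi_{F_{x'}}=\lambda x^++\mu x^-
\]
for some scalars $\lambda$ and $\mu$. Hence $\psi_{F_{x'}}-\mu x'=(\lambda-\mu)x^+x'/(x^++x^-)$. The left side lies in $R$, so it is a Laurent polynomial in the mutated seed. This forces $\lambda=\mu$, and $\psi_{F_{x'}}=\mu x'$.
\end{proof}

\section{Webs for rigid components}\label{sec:main}

We now come to the central argument. Fix a type $\uc$ and a rigid component $Z$ of $\Spa_{\uc}$. Let
\[
B\coloneqq\sum_{Z'\neq Z}b_{Z'},
\]
summed over the other components of $\Spa_{\uc}$.

\subsection{Rigid components are not dominated}

\begin{proposition}\label{prop:key}
Let $Q\in A$ be a nonempty sum of monomials in the Pl\"ucker coordinates, and let $K>0$. Then $Q\cdot(KB-b_Z)\notin A^+$.
\end{proposition}

\begin{proof}
Suppose otherwise. Passing to a homogeneous part, we may assume that the terms of $Q$ all have the same multidegree. Say that each is a product of $e$ Pl\"ucker coordinates. Fix an integer $\ell>2ed^3$. By Proposition~\ref{prop:cone},
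\[
Q\cdot(K^\ell B^\ell-b_Z^\ell)=Q\cdot(KB-b_Z)\sum_{i=0}^{\ell-1}(KB)^ib_Z^{\ell-1-i}\in A^+.
\]
Therefore
\begin{equation}\label{eq:containment}
|b_Z^\ell\,Q|\subset|B^\ell Q|.
\end{equation}
We will construct a point of the left side that cannot lie in the right side.

We apply Lemma~\ref{lem:support} with the $e$ Pl\"ucker factors listed last. Thus
\[
E(z)=\bigl(\C[t]/p_z^rq_z\bigr)^d,\qquad p_z=\prod_{j=1}^\ell(t-jz),\qquad q_z=\prod_{j=\ell+1}^{\ell+e}(t-jz).
\]
A partial flag $G=(G_p)_{0\le p\le N}$ of submodules of $E(z)$ gives a chain $\overline G$ with $\overline G_i=G_{c_1+\dots+c_i}$.

\smallskip
\emph{A family of test chains.} Let $F\in Z$ be rigid, and put $h=\hom(F,F)$. Let $F(z)$ be the base change of $F$ along the homomorphism $\C[t]\to\C[t]$ given by $t\mapsto p_z$. The target is free over the source, with basis $1,t,\dots,t^{\ell-1}$. So $F(z)$ is a continuous family of chains, including at $z=0$. Its underlying module is $(\C[t]/p_z^r)^d$, which we identify with $q_zE(z)\subset E(z)$. Flat base change gives
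\begin{equation}\label{eq:end}
\hom(F(0),F(0))=\ell h.
\end{equation}

For $z\neq0$, the polynomial $p_z$ is a local parameter at each of its roots. So $F(z)$ is a direct sum of $\ell$ chains, each obtained from $F$ by a change of local parameter. The group of such changes is connected, acts on $\Spa_{\uc}$, and normalizes $\Aut(E_r)$. It therefore preserves the open orbit in $Z$. Hence each summand is isomorphic to $F$, after shifting $t$ by the corresponding root.

\smallskip
\emph{A point of $|b_Z^\ell Q|$.} Fix a term of $Q$. For $z\neq0$, refine the $\ell$ summands of $F(z)$ to complete flags, and choose any complete flags in the other $e$ summands of $E(z)$. Formula \eqref{eq:shuffle} gives a partial flag $G(z)$ with
\[
q_z\overline{G(z)}_i=F(z)_i\subset\overline{G(z)}_i\qquad\text{for all }i.
\]
Let $G$ be a limit of $G(z)$ along a sequence $z\to0$. Then $G\in|b_Z^\ell Q|$ by Lemma~\ref{lem:support}, and
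\[
t^e\overline G_i\subset F(0)_i\subset\overline G_i .
\]
So we have morphisms of chains $\iota\colon F(0)\to\overline G$, the inclusion, and $t^e\colon\overline G\to F(0)$.

Composition with these morphisms maps $\Hom(F(0),\overline G)$ and $\Hom(\overline G,F(0))$ to $\Hom(F(0),F(0))$. In each case, an element of the kernel is a map from a module with $d$ generators into $\ker t^e\subset E(0)$, and $\dim\ker t^e=ed$. So each kernel has dimension at most $ed^2$. With \eqref{eq:end}, we obtain
\begin{equation}\label{eq:upper}
\hom(F(0),\overline G)+\hom(\overline G,F(0))\le2\ell h+2ed^2.
\end{equation}

\smallskip
\emph{The contradiction.} By \eqref{eq:containment}, we have $G\in|b_{Z_1}\cdots b_{Z_\ell}Q'|$ for some term $Q'$ of $Q$ and some components $Z_1,\dots,Z_\ell$ different from $Z$. By Lemma~\ref{lem:support}, $G$ is the limit of flags $G'(z)$ along a sequence $z\to0$, where the first $\ell$ summands of $\overline{G'(z)}$ are shifts of chains $F^j\in Z_j$. These chains depend on $z$. None is isomorphic to $F$, since the orbit of $F$ meets only the component $Z$.

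Morphisms respect the eigenvalues of $t$. So
\[
H_z\coloneqq\Hom(F(z),\overline{G'(z)})\cong\bigoplus_{j=1}^\ell\Hom(F,F^j),\qquad
H'_z\coloneqq\Hom(\overline{G'(z)},F(z))\cong\bigoplus_{j=1}^\ell\Hom(F^j,F).
\]
By \eqref{eq:minimal}, we have $\dim H_z+\dim H_z'\geq2\ell h$. A bijective morphism between chains of the same type is an isomorphism. So every morphism $F\to F^j$ has rank at most $N-1$, and every element of $H_z$ has rank at most $\ell N-\ell$.

Pass to a subsequence along which $H_z$ and $H_z'$ have constant dimensions and converge, to subspaces
\[
H_0\subset\Hom(F(0),\overline G)\qquad\text{and}\qquad H_0'\subset\Hom(\overline G,F(0)).
\]
The limit $H_0$ is a $\C[t]$-submodule, and its elements have rank at most $\ell N-\ell$. By \eqref{eq:upper}, its codimension in $\Hom(F(0),\overline G)$ is at most $2ed^2$. Since $t$ acts nilpotently, it follows that $t^{2ed^2}\iota\in H_0$. But $\iota$ has rank $\ell N$, and the kernel of $t$ has dimension $d$. So $t^{2ed^2}\iota$ has rank at least $\ell N-2ed^3$. This contradicts $\ell>2ed^3$.
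\end{proof}

\begin{example}
Rigidity cannot be dropped from Proposition~\ref{prop:key}. Take $r=4$, $d=2$, and $\uc=(1^8)$. The $b_Z$ are then the products of Pl\"ucker coordinates along noncrossing matchings. Let
\[
b=\Delta_{12}\Delta_{34}\Delta_{56}\Delta_{78},\qquad
b'=\Delta_{12}\Delta_{38}\Delta_{47}\Delta_{56},\qquad
b''=\Delta_{16}\Delta_{25}\Delta_{34}\Delta_{78}.
\]
The component of $b$ is a product of four projective lines. It has no open orbit, because the cross-ratio is invariant. Resolving the crossings in $\Delta_{16}\Delta_{25}\Delta_{38}\Delta_{47}$ shows that $b'b''-b^2\in A^+$. Hence $(b+b'+b'')(b'+b''-b)\in A^+$.
\end{example}

\subsection{The vertex}

In the rest of this section we use the standard ladder. Write $\Newt(f)$ for the Newton polytope of $f(m(y))$. By \eqref{eq:expansion}, the polytope $\Newt(b_Z+B)$ is the convex hull of the $\Newt(f)$ for $f\in\M_{\uc}$.

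\begin{theorem}\label{thm:rigid}
For every rigid component $Z$, there is a vertex $\alpha$ of $\Newt(b_Z+B)$ such that $[W_\alpha]$ is a positive multiple of $\psi_Z$.
\end{theorem}

\begin{proof}
By \eqref{eq:expansion}, it suffices to find a vertex outside $\Pi\coloneqq\Newt(B)$. Suppose there is none. Then $\Newt(b_Z)\subset\Pi$, and $\Pi$ is nonempty because $b_Z(m(y))\neq0$ by Lemma~\ref{lem:chart}.

Let $s=d(N-d)$ be the number of variables, and let $P$ be the sum of the monomials whose exponents are the lattice points of $s\Pi$. By Carath\'eodory's theorem, a lattice point of $(s+1)\Pi$ is a nonnegative combination of at most $s+1$ vertices of $\Pi$, with coefficients summing to $s+1$. One coefficient is at least $1$. So the point is the sum of a vertex of $\Pi$ and a lattice point of $s\Pi$.

It follows that every monomial of $P\cdot b_Z(m(y))$ occurs in $P\cdot B(m(y))$. Since $B(m(y))$ has nonnegative coefficients, so does $P\cdot(KB-b_Z)(m(y))$ for large $K$.

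By Lemma~\ref{lem:chart}, we may write the variables $y$ as Laurent monomials in Pl\"ucker coordinates, and then $f=\Delta_{[d]}^r\,f(m(y))$ for every $f\in\M_r$. Clearing denominators gives a nonempty sum $Q$ of Pl\"ucker monomials such that $Q\cdot(KB-b_Z)$ is a nonnegative combination of Pl\"ucker monomials. It lies in $A^+$ by Proposition~\ref{prop:cone}, contradicting Proposition~\ref{prop:key}.
\end{proof}

Together with Proposition~\ref{prop:cluster}, this proves the main theorem up to a nonzero scalar. The next lemma determines the scalar. The uniqueness argument in its proof is the one used for vertices of $F$-polynomials in \cite{Fei}. A polynomial is \emph{primitive} if its coefficients are integers with greatest common divisor $1$.

\begin{lemma}\label{lem:primitive}
If $\alpha$ is a vertex of $\Newt(b_Z+B)$, then $[W_\alpha]$ is primitive.
\end{lemma}

\begin{proof}
We use the dual semicanonical basis \cite{Lusztig,GLS-flag} of the part of $A$ of Pl\"ucker degree $r$. It consists of multihomogeneous polynomials $f_X$ with integer coefficients, indexed by certain modules $X$ over the preprojective algebra of type $A_{N-1}$, and it has the following two properties.
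\begin{itemize}
\item The kernel of each operator $m_j\cdot\partial/\partial m_{j+1}$ is spanned by a subset of the basis.
\item The number $\langle f_X,\alpha'\rangle$ is the Euler characteristic of the variety of filtrations of $X$ of \emph{type} $\alpha'$. Such a filtration has one subquotient for each rung, in order. For a rung from $j$ to $j+1$, the subquotient is supported at the vertex $j$, and its dimension is the value of $\alpha'$ on that rung.
\end{itemize}
By the first property, $\M_{\uc}$ is spanned by some of the $f_X$. One of these has $\alpha$ as a vertex of its Newton polytope. Fix this $X$.

Let $\alpha'$ be a vertex of the convex hull of the types of all filtrations of $X$. Take two filtrations of type $\alpha'$. Their termwise sum and termwise intersection are again filtrations, with types summing to $2\alpha'$. So both have type $\alpha'$, and the two filtrations are equal. Hence $\langle f_X,\alpha'\rangle=1$. Thus this convex hull is $\Newt(f_X)$, and $\langle f_X,\alpha\rangle=1$.

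By Lemma~\ref{lem:nondeg}, $f_X$ is an integer combination of the coefficients of $\Omega_{\uc}$. By \eqref{eq:ladder}, the same combination of the coefficients of $[W_\alpha]$ equals $1$.
\end{proof}

\begin{theorem}\label{thm:main}
For every cluster monomial $x$ in the homogeneous coordinate ring of $\Gr(r,n)$, there is a web $W$ with $x=\pm[W]$. If $x\neq1$, then $W$ can be chosen on the standard ladder.
\end{theorem}

\begin{proof}
The empty web represents $1$. Otherwise, Proposition~\ref{prop:cluster}, Theorem~\ref{thm:rigid}, and Lemma~\ref{lem:primitive} give a primitive invariant $[W_\alpha]$ proportional to $x$. It remains to note that $x$ is primitive.

The variables of the initial seed of rectangular Pl\"ucker coordinates have integer coefficients and remain algebraically independent modulo every prime. If a seed has this property, then $x^++x^-$ is primitive for each of its exchange relations. By Gauss's lemma, the new variable is primitive, and the mutated seed has the same property. So every cluster variable is primitive, and hence so is every cluster monomial.
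\end{proof}

\section{Connections to web bases and promotion}\label{sec:bases}

We close with the consequences for web bases.

\begin{corollary}\label{cor:basis}
For all $r$ and $n$, the ring $R$ has a basis of web invariants that contains every cluster monomial, up to sign.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:cluster}, nonproportional cluster monomials of type $\uc$ are multiples of different $\psi_Z$, so they are linearly independent. They are web invariants by Theorem~\ref{thm:main}. The invariants of the webs on the standard ladder span $R_{\uc}$, by \eqref{eq:ladder} and Lemmas~\ref{lem:nondeg} and~\ref{lem:chart}. So the cluster monomials extend to a basis of web invariants.
\end{proof}

For $r=3$ no choices are needed, and we obtain the conjecture in the original form of \cite{FP}.

\begin{corollary}
Every cluster monomial for $\Gr(3,n)$ is, up to sign, the invariant of a non-elliptic web.
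\end{corollary}

\begin{proof}
Let $x=\pm[W]$ with $W$ as in Theorem~\ref{thm:main}, so that $[W]$ is a positive multiple of some $\psi_Z$. Kuperberg's relations \cite{Kuperberg} preserve the number of proper labelings with each boundary word. They write $[W]$ as a sum of invariants $[U]$ of non-elliptic webs, possibly with repetitions.

Each $U$ lies on a ladder with $N$ uprights. Indeed, each step of the growth algorithm of \cite{KK} is a rung, and further rungs move uprights of flow $0$ or $3$ out of the way. By \eqref{eq:expansion}, each $[U]$ is a nonnegative combination of the dual Springer basis. So each is a nonnegative multiple of $[W]$. The multiples are integers, since $[W]$ is primitive, and they sum to $1$. Hence one $[U]$ equals $[W]$.
\end{proof}

\begin{remark}
A cluster monomial $x$ determines a rectangular fluctuating tableau $T_x$, the label of the component of $F_x$. The cyclic shift of the vectors permutes the cluster monomials and rotates the polygon of lattices $L_0\subset\dots\subset L_n$. Fontaine and Kamnitzer \cite{FK} showed that this rotation acts on components by promotion. So rotating a web for $T_x$ by one block gives a web for the promotion of $T_x$. For the tableaux that come from cluster monomials, this is the compatibility sought in \cite{GPPSS-prom}, at the level of invariants and in every rank.
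\end{remark}

\begin{remark}
Our methods leave several questions open. We do not show that the basis in Corollary~\ref{cor:basis} can be chosen rotation-invariant, or that our webs can be chosen fully reduced in the sense of \cite{GPPSS-4,GPPSS-2}. We also do not address the companion conjecture of \cite{FP,FraserPylyavskyy} that cluster variables are given by possibly nonplanar trees, or the versions of these conjectures for covectors and for other surfaces.
\end{remark}

\end{document}
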